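\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{The Grothendieck conjecture for proper hyperbolic polycurves\\ over finitely generated fields of positive characteristic}
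\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the weak and the strong bi-anabelian form of the Grothendieck conjecture for proper hyperbolic polycurves of any dimension over finitely generated fields of positive characteristic, finite fields included. We first show that a smooth projective aspherical variety whose fundamental group is filtered like that of a polycurve is itself a polycurve, up to universal homeomorphism. We then compare two polycurves fiber by fiber over finite fields. It follows that the fundamental group determines the perfection, and that every Galois-compatible isomorphism of fundamental groups is a limit of geometric ones.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Let $p\neq\ell$ be primes. Let $k$ be the perfect closure of a field finitely generated over $\F_p$; thus $k$ may be finite. For a smooth projective variety $X$ over $k$, write $\Pi_X$ for its \'etale fundamental group, $\Delta_X\subset\Pi_X$ for its geometric fundamental group, and $X^{\pf}$ for its perfection. A \emph{proper hyperbolic polycurve} over $k$ is a variety $Y$ with a tower
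\[
Y=Y_n\to Y_{n-1}\to\dots\to Y_1\to Y_0=\Spec k
\]
in which each arrow is a smooth proper family of geometrically connected curves of genus at least $2$. Products of curves and iterated Kodaira fibrations are examples.

Grothendieck \cite{Gr} predicted that varieties built from hyperbolic curves by successive fibrations are anabelian. A universal homeomorphism does not change the fundamental group, so in characteristic $p$ the object to be recovered is the perfection. We therefore study the natural map
\begin{equation}\label{main}
\Isom_k(X^{\pf},Y^{\pf})\longrightarrow \Isom_{G_k}(\Pi_X,\Pi_Y)/\Inn(\Delta_Y).
\end{equation}
Its target is a profinite set. The prediction takes the following form.

\begin{conjecture}[The Grothendieck conjecture for proper hyperbolic polycurves in characteristic $p$]\label{conj}
Let $X$ and $Y$ be proper hyperbolic polycurves over $k$, with $\dim Y\geq1$.
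\begin{enumerate}[(1)]
\item (Weak form) $\Pi_X\cong\Pi_Y$ over $G_k$ if and only if $X^{\pf}\cong Y^{\pf}$ over $k$.
\item (Strong form) The map (\ref{main}) is injective and has dense image.
\end{enumerate}
\end{conjecture}

\begin{remark}
Density cannot be replaced by surjectivity. Let $X=Y=Y'\times_{k_0}C$, where $C$ is a curve over a finite subfield $k_0\subset k$. The $\widehat\Z$-powers of the Frobenius of $C$ give uncountably many elements of the target of (\ref{main}), while the source is countable.
\end{remark}

We recall the earlier results. In characteristic $0$ the prediction has recently been confirmed in all dimensions.

\begin{theorem}[cf. \cite{Mo99}, \cite{Ho}, \cite{Ca}]
For hyperbolic polycurves over a sub-$p$-adic field, isomorphisms of varieties correspond bijectively to Galois-compatible isomorphisms of fundamental groups, taken modulo geometric inner automorphisms.
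\end{theorem}

\noindent This is due to Mochizuki in dimension at most $2$, to Hoshi in dimension at most $4$, and to Carlson in general. In characteristic $p$ there is a complete theory for curves, of which we quote two parts (see also \cite{Ts}, \cite{Ya}).

\begin{theorem}[cf. \cite{Ta}, \cite{Mo07}, \cite{St02}]
A hyperbolic curve over a finite field is determined as a scheme by its tame fundamental group. A non-isotrivial hyperbolic curve over a finitely generated field of characteristic $p$ is determined, up to Frobenius twist, by its tame fundamental group over the Galois group.
\end{theorem}

\noindent The first higher-dimensional result in characteristic $p$ is the theorem of Hoshi, Sawada and Tsujimura \cite{HST} on configuration spaces of hyperbolic curves. These spaces are not proper in dimension greater than $1$. To our knowledge, Conjecture \ref{conj} was open already for surfaces.

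Our main theorem proves Conjecture \ref{conj}. It does not require $X$ to be a polycurve. Call $X$ \emph{aspherical} if the universal cover of $X_{\bar k}$ has the $\F_\ell$-cohomology of a point. Polycurves are aspherical (Proposition \ref{poly}).

\begin{theorem}[Theorem \ref{strong}, Corollary \ref{bij}]\label{A}
Let $Y$ be a proper hyperbolic polycurve of positive dimension over $k$, and $X$ a smooth projective aspherical variety over $k$.
\begin{enumerate}[(1)]
\item The map (\ref{main}) is injective and has dense image. In particular, $\Pi_X\cong\Pi_Y$ over $G_k$ if and only if $X^{\pf}\cong Y^{\pf}$ over $k$.
\item If the geometric generic fiber of no $Y_j\to Y_{j-1}$ descends to $\overline{\F}_p$, then (\ref{main}) is bijective.
\item Suppose that $k$ is finite and that no connected finite \'etale cover of $Y$ has the same perfection as a product of two polycurves of positive dimension. Then every $G_k$-isomorphism $\Pi_X\to\Pi_Y$ is geometric up to an inner automorphism of $\Pi_Y$.
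\end{enumerate}
\end{theorem}

\begin{corollary}[Corollary \ref{abs}]
Two proper hyperbolic polycurves of positive dimension, over possibly different finitely generated fields of positive characteristic, have isomorphic fundamental groups if and only if their perfections are isomorphic schemes.
\end{corollary}

Non-proper polycurves are not treated here. Three difficulties prevent a direct induction on the dimension.
\begin{itemize}
\item[(P1)] In characteristic $p$, the homotopy sequence of a family of curves is in general not left exact.
\item[(P2)] A variety may carry several towers, and an isomorphism of fundamental groups need not respect the given ones. In characteristic $0$ this is overcome by Mochizuki's Hom-theorem and $p$-adic Hodge theory.
\item[(P3)] Even if the towers are respected, the induced isomorphism for the bases need not be geometric. One then cannot restrict to a generic fiber.
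\end{itemize}

\noindent\underline{Outline of the proof of Theorem \ref{A}}
\begin{description}
\item[(Step 1: section 1)] We isolate the $\ell$-adic properties of the fiber groups that survive (P1). We then show that a morphism from an aspherical variety to a polycurve has, on every fiber, the cohomology of the kernel on fundamental groups, provided that this kernel is of finite type. Statements of this kind over $\mathbb C$ appear in work on the question of Bobadilla and Koll\'ar \cite{LMW}.
\item[(Step 2: section 2)] We resolve (P2) by transporting the tower of $Y$ to $X$, one stage at a time (Theorem \ref{tower}). A variant of the Siu--Beauville theorem \cite{Siu}, \cite{Be} gives a curve over the function field of the preceding stage. The good reduction criterion \cite{Oda}, \cite{Ta}, \cite{Ya} extends it over that whole stage. This step works in every characteristic. For the analogous statement on complex surfaces, see \cite{Ko}.
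\item[(Step 3: section 3)] To an isomorphism that respects the towers we attach one exponent in $\widehat\Z$ for each stage. We compare closed fibers by the theorem of Sa\"idi and Tamagawa \cite{ST}, and glue by means of a fine moduli scheme, as is done for a single curve in \cite{Ta}, \cite{St02} and \cite[Lemma 4.11]{Ya}. If all exponents are integers, the isomorphism is geometric. Otherwise a finite cover splits into a product according to the exponents modulo $\Z$. This resolves (P3).
\item[(Step 4: section 4)] The Frobenius maps of the factors descend from the cover, and their integral powers give the required approximation.\hfill$\Box$
\end{description}

\addcontentsline{toc}{section}{Notation}
\section*{Notation}

\begin{enumerate}[(a)]
\item Homomorphisms of profinite groups are continuous, subgroups are closed, and finite generation is meant topologically. We write $G^{\ell}$ and $G^{p'}$ for the maximal pro-$\ell$ and pro-prime-to-$p$ quotients of $G$, with $G^{0'}=G$. We set $b_1(G):=\dim\Hom(G,\Q_\ell)$. The prime $\ell$ is always invertible in the ground field.
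\item Varieties are integral and geometrically connected. A \emph{curve} over a scheme is a smooth proper morphism whose geometric fibers are connected, one-dimensional and of genus at least $2$. A \emph{polycurve} is a proper hyperbolic polycurve together with its tower. We regard $\Spec k$ as a polycurve of dimension $0$.
\item A \emph{cover} is a connected finite \'etale cover, regarded as a variety over its constant field. We write $X_H$ for the cover attached to an open subgroup $H$. By Stein factorization, a cover of a polycurve is a polycurve.
\item $\widetilde X$ denotes the universal pro-finite \'etale cover of $X_{\bar k}$. If $X$ is aspherical, the Hochschild--Serre spectral sequence gives $H^*(\widetilde X/H,\F_\ell)=H^*(H,\F_\ell)$ for every subgroup $H\subset\Delta_X$.
\item In characteristic $p$, $X^{\pf}$ is the limit of $X$ along Frobenius. We identify the \'etale sites of universally homeomorphic schemes. A universal homeomorphism of varieties induces an isomorphism of perfections.
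\end{enumerate}

\section{Basic results on the fundamental groups of polycurves}

Subsection 1.1 describes the groups attached to the stages of a polycurve. Subsection 1.2 computes the cohomology of the fibers of a morphism to a polycurve.

\medskip\noindent\textbf{Notation of section 1.} Here $k$ is any field, and $p\geq0$ is its characteristic.

\subsection{Groups of surface type}

The following lemma is standard (cf. \cite{St05}).

\begin{lemma}\label{fiber}
Let $B$ be a connected noetherian $k$-scheme and $Y\to B$ a curve with geometric fiber $C$. Then $N:=\Ker(\pi_1(Y)\to\pi_1(B))$ is the image of $\pi_1(C)$. For each open subgroup $U\subset N$, the map $\pi_1(C_U)^{p'}\to U^{p'}$ is an isomorphism.
\end{lemma}
\begin{proof}
The first assertion is \cite[X 1.4]{SGA1}. Choose an open $H\subset\pi_1(Y)$ with $H\cap N=U$. Then $Y_H$ is a curve over a cover of $B$, with geometric fiber $C_U$. So we may assume that $U=N$. Apply \cite[XIII 4.3]{SGA1} to the projection $Y\times_BY\to Y$ and its diagonal section. This gives an action of $\pi_1(Y)$ on $\pi_1(C)^{p'}$ whose restriction to $\pi_1(C)$ is conjugation. Since $\pi_1(C)^{p'}$ is center-free, $\pi_1(C)\to\pi_1(C)^{p'}$ factors through $N$.
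\end{proof}

In particular, $\pi_1(B)$ has an outer action on $N^{p'}=\pi_1(C)^{p'}$, and this action is compatible with base change.

\begin{definition}
A profinite group $N$ is \emph{of finite type} if it is finitely generated, $\mathrm{cd}_\ell N<\infty$, and $H^i(U,\F_\ell)$ is finite for all $i$ and all open $U\subset N$. It is \emph{of surface type}, of genus $g\geq2$, if moreover $\mathrm{cd}_\ell N\leq2$ and
\begin{equation}\label{betti}
b_1(U)=2+(2g-2)[N:U]\qquad\text{for all open }U\subset N.
\end{equation}
\end{definition}

By the Hochschild--Serre spectral sequence, groups of finite type are stable under extensions and under passage to open subgroups. The next lemma is the analogue of a known property of surface groups (cf. \cite{MT}).

\begin{lemma}\label{elastic}
A group $N$ of surface type is center-free. Every finitely generated normal subgroup $R\subset N$ of infinite index is trivial.
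\end{lemma}
\begin{proof}
Let $z$ be central and $U$ open normal. Then $z$ acts trivially on $\Hom(U,\Q_\ell)$, so $b_1(U)=b_1(U\langle z\rangle)$. By (\ref{betti}), $z\in U$. Hence $z=1$.

Suppose that $R\neq1$ has $d$ generators. Choose an open normal $U$ with $e:=[UR:U]\geq2$ and $[N:UR]>d$. A homomorphism $U\to\Q_\ell$ that kills $R\cap U$ is $R$-invariant, because $[R,U]\subset R\cap U$. It therefore extends to $UR$. As $R\cap U$ is generated by $de$ elements,
\[
de\geq b_1(U)-b_1(UR)=(2g-2)(e-1)[N:UR]\geq e[N:UR]>de.
\]
This is a contradiction.
\end{proof}

\begin{proposition}\label{poly}
A polycurve $Y$ is aspherical, and each $N_j:=\Ker(\Delta_{Y_j}\to\Delta_{Y_{j-1}})$ is of surface type. Consequently $\Delta_Y$ is finitely generated and center-free.
\end{proposition}
\begin{proof}
We work over $\bar k$ and use induction on $n=\dim Y$. Set $B:=Y_{n-1}$ and $N:=N_n$. A geometric fiber of $\widetilde Y\to\widetilde B$ is $\varprojlim_UC_U$, in the notation of Lemma \ref{fiber}. By that lemma, each class in $H^1(C_U,\F_\ell)$ comes from $U$, so it dies in the limit. Each class in $H^2(C_U,\F_\ell)$ dies too, since $U$ has open subgroups of index $\ell$. Hence the fibers are acyclic, and $H^*(\widetilde Y,\F_\ell)=H^*(\widetilde B,\F_\ell)=\F_\ell$.

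Acyclicity also gives $H^*(U,\F_\ell)=H^*(C_U,\F_\ell)$ for all open $U\subset N$. The group $N$ is a quotient of the finitely generated group $\pi_1(C)$, and (\ref{betti}) is the Riemann--Hurwitz formula. So $N$ is of surface type. Finally, an extension of center-free groups is center-free.
\end{proof}

\subsection{The cohomology of fibers}

\begin{proposition}\label{const}
Let $T$ be a polycurve over $k=\bar k$, and let $K\in D^b_c(T,\F_\ell)$. If $H^*(\widetilde T,K)$ is finite, then $H^*(\widetilde T,K)\to H^*(K_t)$ is an isomorphism for every geometric point $t$ of $\widetilde T$.
\end{proposition}
\begin{proof}
(Step 1) We show by induction on $\dim T$ that $H^*(\widetilde T,K)=0$ implies $K=0$. This is clear for a point. Let $T\to B$ be the last stage, and $T'\to T$ a cover. The Hochschild--Serre spectral sequence gives $H^*(T'\times_B\widetilde B,K)=0$. By induction, the derived direct image of $K|_{T'}$ on $B$ vanishes.

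Let $C$ be a closed fiber of $T\to B$. By Lemma \ref{fiber}, every cyclic cover of $C$ of degree prime to $p$ is a component of a fiber of some $T'\to B$. Proper base change now gives $H^*(C,K\otimes\chi)=0$ for every character $\chi:\pi_1(C)\to\overline\F_\ell^\times$ of order prime to $p$.

There are infinitely many such $\chi$. For a constructible sheaf $\mathcal G$ on $C$, the group $H^2(C,\mathcal G\otimes\chi)$ is nonzero only if $\chi^{-1}$ is a quotient of the generic stalk of $\mathcal G\otimes\overline\F_\ell$. So we can choose $\chi$ such that this group vanishes for all cohomology sheaves $\mathcal G$ of $K|_C$. The hypercohomology spectral sequence then degenerates, and $H^*(C,\mathcal G\otimes\chi)=0$ for each of them. The vanishing of $H^0$ shows that $\mathcal G$ has no sections with finite support. Hence $\dim\mathcal G_x\leq\operatorname{rk}\mathcal G$ for all $x$. The Grothendieck--Ogg--Shafarevich formula \cite{Ra} reads
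\[
0=(2-2g(C))\operatorname{rk}\mathcal G-\sum_x\bigl(\operatorname{rk}\mathcal G-\dim\mathcal G_x+\mathrm{Sw}_x\mathcal G\bigr).
\]
As $g(C)\geq2$, we obtain $\mathcal G=0$. Thus $K=0$.

(Step 2) In general, a homogeneous basis of $H^*(\widetilde T,K)$ is defined on some cover $T'$. It gives a morphism $\bigoplus_a\F_\ell[-i_a]\to K|_{T'}$. Since $T$ is aspherical, the cone has no cohomology on $\widetilde T$. By Step 1, applied to $T'$, the morphism is an isomorphism. The assertion follows.
\end{proof}

\begin{corollary}\label{fibers}
Let $X$ be a smooth projective aspherical variety over $k$, and $f:X\to T$ a morphism to a polycurve. Assume that $\Delta_X\to\Delta_T$ is surjective, with kernel $M$ of finite type. Let $t$ be a geometric point of $T$.
\begin{enumerate}[(1)]
\item $H^*(X_t,\F_\ell)\cong H^*(M,\F_\ell)$. In particular, $X_t$ is nonempty and connected.
\item The map $\pi_1(X_t)\to M$ is surjective, and its kernel $L$ satisfies $H^1(L,\F_\ell)=0$.
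\end{enumerate}
\end{corollary}
\begin{proof}
We may assume that $k=\bar k$. Lift $t$ to $\widetilde T$. Let $H\subset\Delta_X$ be open, and let $f_H:X_H\to T'$ be the induced morphism to the cover of $T$ attached to the image of $H$. Since $X$ is aspherical,
\[
H^*(\widetilde T,Rf_{H*}\F_\ell)=H^*(X_H\times_{T'}\widetilde T,\F_\ell)=H^*(H\cap M,\F_\ell),
\]
and this is finite. Proposition \ref{const} and proper base change identify it with $H^*((X_H)_t,\F_\ell)$. Taking $H=\Delta_X$ gives (1). In degree $0$, all $(X_H)_t$ are connected, so $\pi_1(X_t)\to M$ is surjective. In degree $1$, we get $H^1(L,\F_\ell)=\varinjlim_HH^1(H\cap M,\F_\ell)=0$.
\end{proof}

\section{The group-theoretical reconstruction of towers}

The goal of this section is Theorem \ref{tower}. Subsection 2.1 constructs a fibration over a curve from a quotient of surface type. Subsection 2.2 applies this construction to generic fibers and extends the resulting curves.

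\medskip\noindent\textbf{Notation of section 2.} The field $k$ is still arbitrary. When no coefficients are shown, $H^1$ has coefficients in $\Q_\ell$.

\subsection{Fibrations over curves}

The following is the variant of the Siu--Beauville theorem that we need. The use of Albanese varieties of covers is modeled on the complex case (cf. \cite{Be}).

\begin{proposition}\label{SB}
Let $Z$ be a normal projective variety over an algebraically closed field $\Omega$. Let $\pi_1(Z)\to N$ be a surjection onto a group of surface type of genus $g$, whose kernel $P$ has finite $H^1(P,\F_\ell)$. Then there are a curve $D$ over $\Omega$ and a morphism $h:Z\to D$ with $h_*\mathcal O_Z=\mathcal O_D$ such that the following hold.
\begin{enumerate}[(1)]
\item The surjection factors through $\pi_1(D)\to N$, and $\pi_1(D_V)^\ell\cong V^\ell$ for all open $V\subset N$.
\item A one-dimensional closed subvariety of $Z$ is contracted by $h$ if and only if the fundamental group of its normalization has trivial image in $N$.
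\end{enumerate}
\end{proposition}
\begin{proof}
(Step 1) We construct an abelian variety. For each open $V\subset N$ there is an exact sequence
\begin{equation}\label{infres}
0\to H^1(V)\to H^1(Z_V)\to\Hom(P,\Q_\ell).
\end{equation}
The last term has finite dimension $b$, and the image of $H^1(Z_V)$ in it grows as $V$ shrinks. So there is an open normal $U_0\subset N$ such that $H^1(Z_V)=H^1(Z_{U_0})+H^1(V)$ for all open $V\subset U_0$. Fix $U\subsetneq U_0$ open and normal in $N$, and set $G:=U_0/U$.

As $Z_U$ is normal and projective, its Albanese morphism induces an isomorphism on $H^1$. Let $A$ be the quotient of $\mathrm{Alb}(Z_U)$ by the image of $\sum_{\gamma\in G}\gamma$. Then
\[
H^1(A)=\sum_{\gamma\in G}(\gamma-1)H^1(Z_U)\subset H^1(U),
\]
by the choice of $U_0$. Moreover $A\neq0$, since $b_1(U)>b_1(U_0)$.

(Step 2) We construct $h$. Since $\mathrm{cd}_\ell U\leq2$, every product of four classes from $H^1(A)$ vanishes in $H^4(Z_U,\Q_\ell)$. The square of an ample class on $A$ is a sum of such products. Hence $Z_U$ contains no surface that is generically finite over its image in $A$. The map $Z_U\to A$ is nonconstant, so its image has dimension $1$. This map is $N/U$-equivariant up to translations. Therefore $N/U$ acts on its Stein factorization. Dividing by $N/U$, we obtain a morphism $h:Z\to D$ onto a smooth proper one-dimensional variety, with $h_*\mathcal O_Z=\mathcal O_D$.

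(Step 3) We show that $N$ is a quotient of $G_{\Omega(D)}$. Let $\xi$ be the generic point of $D$. We have an exact sequence
\[
1\to\pi_1(Z_{\bar\xi})\to\pi_1(Z_\xi)\to G_{\Omega(D)}\to1,
\]
and $\pi_1(Z_\xi)\to\pi_1(Z)$ is surjective because $Z$ is normal. So the image $R$ of $\pi_1(Z_{\bar\xi})$ in $N$ is normal. It is finitely generated by \cite[X 2.9]{SGA1}. Each connected component of the preimage of $Z_{\bar\xi}$ in $Z_U$ maps to a single geometric point of $A$. Hence the nonzero space $H^1(A)\subset\Hom(U,\Q_\ell)$ vanishes on $R\cap U$, and $R$ has infinite index. By Lemma \ref{elastic}, $R=1$.

(Step 4) We show that this quotient is unramified. Each open $V\subset N$ defines a finite separable morphism $D_V\to D$ of degree $[N:V]$, with $D_V$ smooth, and a surjection $Z_V\to D_V$.

Let $E$ be the normalization of a one-dimensional closed subvariety of $Z$ that dominates $D$. The inertia groups of $G_{\Omega(E)}$ die in $N$, and they map onto open subgroups of the inertia groups of $G_{\Omega(D)}$. So the latter have finite image in $N$. Thus every homomorphism $V\to\Q_\ell$ is unramified on $D_V$. Together with (\ref{infres}) and the injectivity of $H^1(D_V)\to H^1(Z_V)$, this gives
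\[
b_1(V)\leq2g(D_V)\leq b_1(V)+b.
\]
Put $\epsilon(V):=(2g(D_V)-2)/[N:V]$. By (\ref{betti}),
\[
2g-2\leq\epsilon(V)\leq2g-2+b/[N:V].
\]
By the Riemann--Hurwitz formula, $\epsilon(V)$ does not decrease as $V$ shrinks. Since $N$ is infinite, $\epsilon(V)=2g-2$ for all $V$. Hence $D$ has genus $g$ and every $D_V\to D$ is \'etale.

We obtain a surjection $\pi_1(D)\to N$. For each $V$, the torsion-free $\Z_\ell$-module $\pi_1(D_V)^{\mathrm{ab},\ell}$ surjects onto $V^{\mathrm{ab},\ell}$, which has the same rank. These two modules are therefore equal. So each class in $H^1(D_V,\F_\ell)$ dies for smaller $V$, and $\Ker(\pi_1(D)\to N)$ has no nontrivial $\ell$-quotient. This proves (1). A subvariety as in (2) is either contracted, or its fundamental group has open image in $\pi_1(D)$. This proves (2).
\end{proof}

\subsection{The construction of the tower}

\begin{lemma}\label{extend}
Let $T$ be a smooth variety over $k$ with function field $\kappa$, and $D$ a curve over $\kappa$. Assume that the outer action of $G_\kappa$ on $\pi_1(D_{\bar\kappa})^\ell$ factors through $\pi_1(T)$.
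\begin{enumerate}[(1)]
\item $D$ extends to a curve $T^+\to T$.
\item Let $D'\to D$ be a Galois cover such that $D'$ is a curve over $\kappa$ satisfying the same assumption. Then $D'$ extends to a cover of $T^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
A curve over a discretely valued field has good reduction if inertia acts trivially, as outer automorphisms, on its geometric pro-$\ell$ fundamental group. This is the criterion of Oda and Tamagawa \cite{Oda}, \cite[Theorem 5.3]{Ta}. Our residue fields may be imperfect, and a complete proof in that generality is given in \cite[Theorem 3.8]{Ya}. So $D$ extends over all points of codimension $1$. A curve over the complement of a closed subset of codimension at least $2$ in a regular scheme extends to the whole scheme \cite{MB}. This proves (1).

A geometrically connected Galois cover between two curves with good reduction extends to a finite \'etale cover of their smooth models \cite[Lemma 5.5]{Ta}. Hence $D'$ is unramified over all points of $T^+$ of codimension $1$. Now (2) follows from Zariski--Nagata purity.
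\end{proof}

\begin{theorem}\label{tower}
Let $X$ be a smooth projective aspherical variety over $k$. Let
\[
\Delta_X=M_0\supset M_1\supset\dots\supset M_n=1
\]
be normal subgroups of $\Pi_X$ such that each $M_j/M_{j+1}$ is of surface type. Then there are a polycurve $T$ of dimension $n$ over $k$ and a universal homeomorphism $X\to T$ over $k$ such that $M_j=\Ker(\Pi_X\to\Pi_{T_j})$ for all $j$.
\end{theorem}
\begin{proof}
All $M_j$ are of finite type. Suppose that $j<n$ and that we have a morphism $X\to T_j$ to a polycurve, inducing $\Pi_X/M_j\cong\Pi_{T_j}$. This holds for $j=0$. Let $\kappa$ be the function field of $T_j$, and set
\[
N:=M_j/M_{j+1},\qquad Q:=\Pi_X/M_{j+1}.
\]

(Step 1) We construct a curve over $\kappa$. The generic fiber $X_\kappa$ is regular, and it is geometrically connected by Corollary \ref{fibers}. So the normalization $Z$ of $(X_{\bar\kappa})_{\mathrm{red}}$ is a normal projective variety, and $Z\to X_{\bar\kappa}$ is a universal homeomorphism. By Corollary \ref{fibers}(2), $\pi_1(Z)\to N$ is surjective, and its kernel $P$ satisfies $H^1(P,\F_\ell)=H^1(M_{j+1},\F_\ell)$. This group is finite. Proposition \ref{SB} yields $h:Z\to D$.

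The subgroup $P$ is normal in $\pi_1(X_\kappa)$. By Proposition \ref{SB}(2), $G_\kappa$ permutes the one-dimensional subvarieties contracted by $h$. So it preserves the subfield $\bar\kappa(D)\subset\bar\kappa(Z)$. Thus $h$ descends to the perfect closure of $\kappa$, and then to a morphism $Z_1\to D_1$ over a finite purely inseparable extension $\kappa_1/\kappa$. Here $Z_1\to X_\kappa$ is a finite universal homeomorphism.

In characteristic $0$, put $D_\kappa:=D_1$. In characteristic $p$, since $X_\kappa$ is normal, the $p^a$-th power map of $Z_1$ factors through $X_\kappa$ for large $a$. Let $D_\kappa$ be the base change of $D_1$ along the $p^a$-th power map $\kappa_1\to\kappa$. In both cases we get a $\kappa$-morphism $X_\kappa\to D_\kappa$ that induces $\pi_1(Z)\to\pi_1(D)$ on geometric fundamental groups.

The surjection $\pi_1(X_\kappa)\to\pi_1(D_\kappa)$ has the same kernel as $\pi_1(Z)\to\pi_1(D)$, and this kernel dies in $N$. Hence the surjection $\pi_1(X_\kappa)\to Q$ factors through
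\[
\psi:\pi_1(D_\kappa)\twoheadrightarrow Q .
\]
The map $\psi$ lies over $G_\kappa\to\Pi_{T_j}$ and restricts to $\pi_1(D)\twoheadrightarrow N$.

(Step 2) We extend the curve. Let $H\subset Q$ be open and normal. Let $T'$ be the cover of $T_j$ attached to the image of $H$, and $\kappa'$ its function field. The cover $D_H$ of $D_\kappa$ attached to $\psi^{-1}(H)$ is a curve over $\kappa'$. Its geometric pro-$\ell$ fundamental group is $(H\cap N)^\ell$, by Proposition \ref{SB}(1). The outer action of $G_{\kappa'}$ on this group factors through $H/(H\cap N)=\pi_1(T')$.

Taking $H=Q$ in Lemma \ref{extend}(1), we see that $D_\kappa$ extends to a curve $T_{j+1}\to T_j$. By Lemma \ref{extend}(2), applied over $T'$, every $D_H$ extends to a cover of $T_{j+1}$. Therefore $\psi$ factors through $\Pi_{T_{j+1}}$.

(Step 3) We extend the morphism. The polycurve $T_{j+1}$ contains no rational curves over $\bar k$. A rational map from a smooth projective variety to a projective variety without rational curves is a morphism \cite[Corollary 1.44]{De}. So $X_\kappa\to D_\kappa$ extends to a $T_j$-morphism $X\to T_{j+1}$. The projection $\Pi_X\to Q$ now factors into surjections
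\[
\Pi_X\twoheadrightarrow\Pi_{T_{j+1}}\twoheadrightarrow Q.
\]
The kernel of the second map is the image of $M_{j+1}$, so it is finitely generated. It is a normal subgroup of $\Ker(\Pi_{T_{j+1}}\to\Pi_{T_j})$ with infinite quotient $N$. By Proposition \ref{poly} and Lemma \ref{elastic}, it is trivial. This completes the induction.

(Step 4) We have obtained $X\to T_n$, inducing an isomorphism of fundamental groups. By Corollary \ref{fibers}(1), each geometric fiber has the cohomology of a point. A proper scheme of dimension $d$ has nonzero $H^{2d}$, so each geometric fiber is a single point. Hence the proper morphism $X\to T_n$ is a universal homeomorphism.
\end{proof}

\section{The case of filtered isomorphisms}

We now study isomorphisms that respect given towers. Subsection 3.1 defines their degrees and compares closed fibers. Subsection 3.2 treats integral exponents, and subsection 3.3 treats arbitrary ones.

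\medskip\noindent\textbf{Notation of section 3.}
\begin{itemize}
\item $k$ is the perfect closure of a field finitely generated over $\F_p$. We put $\F:=\overline\F_p\subset\bar k$ and $k_0:=k\cap\F$. We write $\sigma$ for the $p$-th power automorphism of $\F$.
\item We fix an integer $m\geq3$ prime to $p$. A \emph{level structure} on a curve $\pi:C\to S$ is a trivialization of $R^1\pi_*\Z/m$. Curves of a given genus with level structure have a fine moduli scheme $\cM$, separated and of finite type over $\F_p$ (cf. \cite{Se}).
\item Let $B$ be a polycurve over $k$. Choose a smooth variety $S$ over $k_0$ whose function field has perfect closure $k$, such that $B$ comes from a smooth proper $S$-scheme $\cB$. We call $\cB$ a \emph{model} of $B$. The map $\Pi_B\to\pi_1(\cB)$ is surjective. After shrinking $S$, finitely many given curves over $B^{\pf}$, with their level structures, extend to $\cB^{\pf}$.
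\item $X$ and $Y$ are polycurves of dimension $n$ over $k$. A \emph{tower isomorphism} $X\to Y$ is a compatible family of $k$-isomorphisms $X_j^{\pf}\to Y_j^{\pf}$. A $G_k$-isomorphism $\Pi_X\to\Pi_Y$ is \emph{filtered} if it induces $\Pi_{X_j}\cong\Pi_{Y_j}$ for all $j$.
\end{itemize}

\subsection{Degrees and closed fibers}

Let $\widehat\Z':=\prod_{r\neq p}\Z_r$. The homomorphism $\widehat\Z\to\widehat\Z'^\times$, $\alpha\mapsto p^\alpha$, is injective, because $p$ has order $a$ modulo $p^a-1$.

For a curve $C$ over an algebraically closed extension of $\F$, we have canonically $H^2(\pi_1(C)^{p'},\widehat\Z')=\widehat\Z'(-1)$. An isomorphism $\iota:\pi_1(C_1)^{p'}\to\pi_1(C_2)^{p'}$ therefore acts on $H^2$ by a scalar $\deg\iota\in\widehat\Z'^\times$. This is the action on cyclotomes (cf. \cite{Ts}). We use two facts.
\begin{enumerate}[(D1)]
\item Over an algebraically closed field, an isomorphism $C_1^{\pf}\to C_2^{\pf}$ is the $a$-th relative Frobenius, for some $a\in\Z$, followed by an isomorphism of curves. Its degree is $p^a$. So there are finitely many such isomorphisms of each degree. Each is determined by its degree and its action on $H^1(-,\Z/m)$ \cite{Se}. By passage to the geometric generic fiber, the last two statements also hold over an integral perfect base.
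\item For $C$ over $\F$ and $\alpha\in\widehat\Z$, the canonical isomorphism of schemes $C\to C\otimes_{\F,\sigma^\alpha}\F$ has degree $p^\alpha$. Indeed, it preserves the class of a point, and $\sigma^\alpha$ raises roots of unity to the power $p^\alpha$.
\end{enumerate}

A filtered isomorphism $\phi$ induces isomorphisms between the groups $N_j^{p'}$ of $X$ and $Y$. By Lemma \ref{fiber}, these have degrees $d_1(\phi),\dots,d_n(\phi)$. The degrees are multiplicative and continuous in $\phi$, and depend only on $\phi$ modulo $\Inn(\Delta_Y)$. They do not change when we pass to corresponding covers of $X$ and $Y$, since restriction on $H^2$ is multiplication by the same index on both sides. For a tower isomorphism, they lie in $p^\Z$.

We use the following theorem of Sa\"idi and Tamagawa.

\begin{theorem}[{\cite[Theorem 1]{ST}}]\label{ST}
Let $C_1,C_2$ be curves over a finite field. Every isomorphism between their geometrically pro-prime-to-$p$ fundamental groups is induced by an isomorphism of schemes between the corresponding pro-covers.
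\end{theorem}

Since $\pi_1(C_{i,\F})^{p'}$ is center-free, the arithmetic group is determined by the outer Galois action. So an isomorphism $\pi_1(C_{1,\F})^{p'}\to\pi_1(C_{2,\F})^{p'}$ compatible with the outer Galois actions is induced, up to an inner automorphism, by an isomorphism of schemes $C_{1,\F}\to C_{2,\F}$.

\begin{lemma}\label{point}
Let $\cB$ be a smooth variety over $k_0$. For $i=1,2$, let $C_i$ be a curve over $\cB^{\pf}$, and let $\rho_i:\pi_1(\cB)\to\Out(F_i)$ be the outer action on the pro-prime-to-$p$ fundamental group $F_i$ of a geometric fiber. Suppose given
\begin{enumerate}[(a)]
\item an automorphism $\theta$ of $\pi_1(\cB)$ over $G_{k_0}$ and a permutation $\tau$ of $\cB(\F)$ such that, for each $b\in\cB(\F)$, the map $\theta$ carries the Galois section of $b$ to a $\Delta_{\cB}$-conjugate of that of $\tau(b)$, over a sufficiently large finite field;
\item an isomorphism $\iota:F_1\to F_2$ with $\iota\rho_1(\gamma)\iota^{-1}=\rho_2(\theta(\gamma))$ for all $\gamma\in\pi_1(\cB)$;
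\item a level structure on $C_1$.
\end{enumerate}
Give $C_2$ the level structure induced by $\iota$, and let $\zeta_i:\cB^{\pf}\to\cM$ be the classifying morphisms. Then $\deg\iota=p^\alpha$ for some $\alpha\in\widehat\Z$, and
\[
\zeta_2(\tau(b))=\sigma^\alpha\zeta_1(b)\qquad\text{for all }b\in\cB(\F).
\]
\end{lemma}
\begin{proof}
By (b) and (c), $\rho_2$ is trivial on $H^1(F_2,\Z/m)$, so the level structure on $C_2$ is defined. Fix $b$. By (a), we can choose paths in $\cB_\F$ from the base point to $b$ and to $\tau(b)$ such that $\theta$ matches the two sections exactly. Along these paths, $\iota$ becomes an isomorphism $\pi_1(C_{1,b})^{p'}\to\pi_1(C_{2,\tau(b)})^{p'}$. It has the same degree, respects the level structures, and is compatible with the outer Galois actions over a finite field.

By Theorem \ref{ST}, it is induced by an isomorphism of schemes. This factors as the canonical map $C_{1,b}\to C_{1,b}\otimes_{\F,\sigma^\alpha}\F$ followed by an $\F$-isomorphism, for some $\alpha\in\widehat\Z$. Hence $\zeta_2(\tau(b))=\sigma^\alpha\zeta_1(b)$. By (D2), $\deg\iota=p^\alpha$, so $\alpha$ does not depend on $b$.
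\end{proof}

The next lemma is a form of \cite[Theorem 1.2.1]{St02}.

\begin{lemma}\label{count}
Let $W$ be a variety over $\F$, let $u_1,u_2:W^{\pf}\to\cM$ be morphisms, and let $\delta\in\widehat\Z\setminus\Z$. If $u_2(w)=\sigma^\delta u_1(w)$ for all $w\in W(\F)$, then $u_1$ is constant on $W(\F)$.
\end{lemma}
\begin{proof}
Suppose not. Restrict to a suitable smooth affine one-dimensional variety $E$ mapping to $W$, and compose with a $p$-power of a suitable regular function on an affine open subset of $\cM$. We get regular functions $f_1,f_2$ on $E$, with $f_1$ nonconstant and $f_2(w)=\sigma^\delta f_1(w)$ for all $w\in E(\F)$. All of these are defined over some $\F_{p^e}$.

Let $r$ be a multiple of $e$. Choose $a\in\Z$ with $a\equiv\delta\pmod r$ and $|a|\leq r/2$. Consider the function $f_2-f_1^{p^a}$ if $a\geq0$, and $f_2^{p^{-a}}-f_1$ if $a<0$. It has degree $O(p^{r/2})$ and vanishes on $E(\F_{p^r})$, which has $(1+o(1))p^r$ elements. So it is zero for large $r$. Then $\sigma^{\delta-a}$ fixes the values of $f_1$, that is, all but finitely many elements of $\F$. Hence $\delta=a$, a contradiction.
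\end{proof}

\subsection{Integral exponents}

\begin{proposition}\label{integral}
Let $\phi:\Pi_X\to\Pi_Y$ be filtered, with $d_j(\phi)\in p^\Z$ for all $j$. Then $\phi$ is induced by a tower isomorphism, modulo $\Inn(\Delta_Y)$.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Put $B:=X_{n-1}$. By induction, we may identify $Y_{n-1}^{\pf}$ with $B^{\pf}$ and assume that $\phi$ is an isomorphism over $\Pi_B$. Let $N_X$ and $N_Y$ be the kernels of the maps to $\Pi_B$. Write $d_n(\phi)=p^a$.

Consider the open normal subgroups $H\subset\Pi_X$ for which the last stage $X_H\to B_H$ has a level structure. They are cofinal, since any $H$ can be replaced by the kernel of its action on $H^1(H\cap N_X,\Z/m)$. For such an $H$, both $X_H$ and $Y_{\phi(H)}$ give curves over $B_H^{\pf}$. Extend them to a model, and apply Lemma \ref{point} with $\theta$ and $\tau$ the identity. It shows that $\zeta_2$ is the composite of $\zeta_1$ with the $a$-th power of Frobenius. Indeed, this holds on $\F$-points, the source is reduced, and $\cM$ is separated. Since $\cM$ is a fine moduli scheme, we obtain an isomorphism
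\[
f_H:X_H^{\pf}\to Y_{\phi(H)}^{\pf}
\]
over $B_H^{\pf}$. It has degree $p^a$ and acts on $H^1(-,\Z/m)$ of the fibers as $\phi$ does.

For $\gamma\in\Pi_X/H$, the map $\phi(\gamma)^{-1}\circ f_H\circ\gamma$ is again an isomorphism over $B_H^{\pf}$ with these two properties. By (D1), it equals $f_H$. So $f_H$ is equivariant, and it descends to a $B^{\pf}$-isomorphism $X^{\pf}\to Y^{\pf}$ of degree $p^a$. By (D1) there are finitely many of these. Hence one of them, say $f$, occurs for a cofinal family of $H$.

Choose a representative $f_*:\Pi_X\to\Pi_Y$ over $\Pi_B$. For each $H$ in this family, the existence of the equivariant lift $f_H$ means that $f_*$ and $\phi$ agree modulo $\phi(H)$, up to conjugation by an element of $N_Y$. By compactness of $N_Y$, a single element works for all $H$.
\end{proof}

\subsection{Arbitrary exponents}

Let $\{1,\dots,n\}=I_0\sqcup I_1\sqcup\dots\sqcup I_s$ be a partition, where only $I_0$ may be empty. Let $W_0$ be a polycurve over $k$, and let $W_1,\dots,W_s$ be polycurves over $k_0$, with $\dim W_c=|I_c|$. The product
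\begin{equation}\label{product}
W_0\times_{k_0}W_1\times_{k_0}\dots\times_{k_0}W_s
\end{equation}
is a polycurve over $k$. Its $j$-th stage is the product of the stages of the $W_c$ of dimensions $|I_c\cap[1,j]|$.

Put $p^e:=|k_0|$. For $c\geq1$, the \emph{partial Frobenius} $\Phi_c$ is the $p^e$-th power map on $W_c$ and the identity on the other factors. It is a tower automorphism, with $d_j(\Phi_c)=p^e$ for $j\in I_c$ and $d_j(\Phi_c)=1$ otherwise.

\begin{definition}
We say that $X$ \emph{splits} along the partition if some cover of $X$ is tower isomorphic, over its constant field, to a product of the form (\ref{product}).
\end{definition}

\begin{proposition}\label{split}
Let $\phi:\Pi_X\to\Pi_Y$ be filtered. Then $d_j(\phi)=p^{\alpha_j}$ with $\alpha_j\in\widehat\Z$. Moreover, $X$ splits along the partition given by the classes of the $\alpha_j$ in $\widehat\Z/\Z$, where $I_0:=\{j\mid\alpha_j\in\Z\}$.
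\end{proposition}
\begin{proof}
We use induction on $n$, and may freely pass to corresponding covers of $X$ and $Y$. Let $I_0,\dots,I_s$ denote the partition of $\{1,\dots,n-1\}$ for the induced isomorphism $\phi_B$ of the bases. By induction, we may take $B:=X_{n-1}$ to be a product (\ref{product}), up to perfection. We have $\Delta_B=\prod_c\Delta_{W_c}$, and covers of $W_{c,\bar k}$ descend to $\F$ for $c\geq1$ \cite[X 1.7, 1.8]{SGA1}. So every cover of $B$ is dominated by a product of the same shape, over a finite extension of $k$. Thus we may also assume that $X\to B$ has a level structure.

(Step 1) We describe $\phi_B$. Take a model of $B$ of the form $\cB=\cW_0\times\cW_1\times\dots\times\cW_s$, where $\cW_0$ is a model of $W_0$ and $\cW_c=W_c$ for $c\geq1$. The groups $\Pi_B$ and $\pi_1(\cB)$ are the fiber products over $G_{k_0}$ of the fundamental groups of the factors. On either group, $\Phi_{c*}$ acts only on the factor $\Pi_{W_c}$. It acts there by an inner automorphism, since the absolute Frobenius induces the trivial outer automorphism. So $\Phi_{c*}^\beta$ is defined for $\beta\in\widehat\Z$, compatibly on both groups.

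Since $\widehat\Z=\Z+e\widehat\Z$, we can choose $\beta_c\in\widehat\Z$ with $\alpha_j-e\beta_c\in\Z$ for all $j\in I_c$. Put
\[
\theta:=\prod_{c\geq1}\Phi_{c*}^{\beta_c},\qquad \gamma_0:=0,\qquad\gamma_c:=e\beta_c\quad(c\geq1).
\]
The elements $\gamma_0,\dots,\gamma_s$ are pairwise distinct modulo $\Z$. All degrees of $\phi_B\circ\theta^{-1}$ lie in $p^\Z$. By Proposition \ref{integral}, we may identify $Y_{n-1}^{\pf}$ with $B^{\pf}$ and assume that $\phi_B=\theta$.

(Step 2) We compare the fibers. Shrink $\cW_0$ so that $X$ and $Y$ extend to curves over $\cB^{\pf}$. Define a permutation of $\cB(\F)$ by
\[
\tau(w_0,\dots,w_s):=(\sigma^{\gamma_0}w_0,\dots,\sigma^{\gamma_s}w_s).
\]
The pair $(\theta,\tau)$ satisfies condition (a) of Lemma \ref{point}. For positive integers $\beta_c$ this is functoriality, and the general case follows by continuity. Let $\iota$ be the isomorphism of the groups $N_n^{p'}$ induced by $\phi$. The lemma gives $d_n(\phi)=p^{\alpha_n}$ and
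\[
\zeta_Y(\sigma^{\gamma_0}w_0,\dots,\sigma^{\gamma_s}w_s)=\sigma^{\alpha_n}\zeta_X(w_0,\dots,w_s).
\]
Fix $c$. The morphism $\zeta_Y$ commutes with $\sigma^{-\gamma_c}\in G_{k_0}$. Hence
\[
\zeta_Y(\sigma^{\gamma_0-\gamma_c}w_0,\dots,w_c,\dots,\sigma^{\gamma_s-\gamma_c}w_s)=\sigma^{\alpha_n-\gamma_c}\zeta_X(w_0,\dots,w_s).
\]
Let $w_c$ vary while the other coordinates stay fixed. By Lemma \ref{count}, $\zeta_X$ does not depend on $w_c$ unless $\alpha_n\equiv\gamma_c\pmod\Z$. This congruence holds for at most one $c$.

(Step 3) Suppose that it holds for $c$. After a finite extension of $k_0$, the projection $\cB\to\cW_c$ has a section, and so $\zeta_X$ factors through $\cW_c^{\pf}$. Thus $X$ is pulled back from a curve over $W_c^{\pf}$. A Frobenius twist of this curve descends to a curve $W_c^+\to W_c$ and has the same perfection. Replacing $W_c$ by $W_c^+$ gives the splitting, with $n$ added to $I_c$.

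If the congruence holds for no $c$, then $\zeta_X$ is constant. So $X$ is pulled back from a curve over $k_0$. We add this curve as a new factor, with $I_{s+1}=\{n\}$.
\end{proof}

\begin{lemma}\label{descend}
Suppose that $X$ splits along $I_0,\dots,I_s$. Then there are an integer $e>0$ and tower automorphisms $\Psi_1,\dots,\Psi_s$ of $X$ itself, such that $d_j(\Psi_c)=p^e$ for $j\in I_c$ and $d_j(\Psi_c)=1$ otherwise.
\end{lemma}
\begin{proof}
Let $X'$ be a cover that is tower isomorphic to a product, and $\Phi_c$ a partial Frobenius of $X'$. Choose an open subgroup $\Delta''\subset\Delta_{X'}$ that is normal in $\Pi_X$. Let $X''$ be the corresponding cover of $X_{\bar k}$. Since $\Delta_{X'}$ has finitely many subgroups of each index, a power of $\Phi_c$ lifts to a tower automorphism $\Psi$ of $X''$ over $\bar k$.

Let $A$ be the group of tower automorphisms of $X''$ over $\bar k$ all of whose degrees are $1$. By (D1) and induction on the stages, $A$ is finite. It is normalized by $\Psi$. The group $\Gamma:=\Pi_X/\Delta''$ acts semilinearly on the tower $X''$ itself, before perfection. So conjugation by $\Gamma$ preserves the integers $a$ of (D1). Hence $\gamma\Psi\gamma^{-1}\in A\Psi$ for all $\gamma\in\Gamma$.

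Choose $r>0$ such that $\Psi^r$ centralizes $A$. For $u\in A$ we have $(u\Psi)^r\in A\Psi^r$, and so $(u\Psi)^{r|A|}=\Psi^{r|A|}$. Thus $\Psi^{r|A|}$ commutes with $\Gamma$. As $X''\to X$ is Galois with group $\Gamma$, it descends to a tower automorphism of $X$. Taking further powers makes $e$ independent of $c$.
\end{proof}

\section{The bi-anabelian results}

We combine sections 2 and 3. Subsection 4.1 proves the relative statements, and subsection 4.2 the absolute one.

\medskip\noindent\textbf{Notation of section 4.} In subsection 4.1, $k$ is as in section 3, $Y$ is a polycurve of dimension $n\geq1$ over $k$, and $X$ is a smooth projective aspherical variety over $k$.

\subsection{The weak and strong bi-anabelian results}

The group $\Delta_Y$ is finitely generated and center-free. So the target of (\ref{main}) is identified with the set of outer isomorphisms $\Delta_X\to\Delta_Y$ compatible with the outer Galois actions. This is a profinite set, and for $X=Y$ it is a profinite group.

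\begin{lemma}\label{inj}
A $k$-automorphism $f$ of $Y^{\pf}$ that is trivial in $\Out(\Delta_Y)$ is the identity.
\end{lemma}
\begin{proof}
We work over $\bar k$. Let $\pi_j:Y^{\pf}\to Y_j^{\pf}$ be the projection. Assume inductively that $\pi_{j-1}f=\pi_{j-1}$. Then $\pi_jf$ and $\pi_j$ induce homomorphisms $\Delta_Y\to\Delta_{Y_j}$ over $\Delta_{Y_{j-1}}$, and these differ by conjugation by some element. The image of this element in $\Delta_{Y_{j-1}}$ is central, hence trivial.

Let $V$ and $C$ be the fibers of $Y$ and $Y_j$ over a closed point of $Y_{j-1}$. By the above, the two surjections $V^{\pf}\to C^{\pf}$ induce the same map on $H^1(-,\Z_\ell)$. After composition with a relative Frobenius, they are surjections of varieties $V\to C'$. They induce the same homomorphism of Albanese varieties. So, as maps to the Jacobian of $C'$, they differ by a translation that preserves $C'$. This translation is trivial, since $C'$ has genus at least $2$. Hence $\pi_jf=\pi_j$.
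\end{proof}

\begin{theorem}[Strong bi-anabelian result]\label{strong}
The map (\ref{main}) is injective and has dense image. In particular, $\Pi_X\cong\Pi_Y$ over $G_k$ if and only if $X^{\pf}\cong Y^{\pf}$ over $k$.
\end{theorem}
\begin{proof}
Injectivity follows from Lemma \ref{inj}. Let $\phi:\Pi_Y\to\Pi_X$ be a $G_k$-isomorphism; it suffices to approximate such a $\phi$. By Proposition \ref{poly}, the subgroups $M_j:=\phi(\Ker(\Pi_Y\to\Pi_{Y_j}))$ satisfy the hypotheses of Theorem \ref{tower}. So $X^{\pf}\cong T^{\pf}$ for a polycurve $T$ such that $\phi:\Pi_Y\to\Pi_T$ is filtered.

By Proposition \ref{split}, $d_j(\phi)=p^{\alpha_j}$, and $Y$ splits along the associated partition $I_0,\dots,I_s$. Let $e$ and $\Psi_1,\dots,\Psi_s$ be as in Lemma \ref{descend}, applied to $Y$. Choose $\beta_c\in\widehat\Z$ with $\alpha_j-e\beta_c\in\Z$ for $j\in I_c$. Put $\theta:=\Psi_{1*}^{\beta_1}\circ\dots\circ\Psi_{s*}^{\beta_s}$. Then $\phi\circ\theta^{-1}$ is filtered, and all its degrees lie in $p^\Z$. By Proposition \ref{integral}, it is induced by a tower isomorphism $f$. Therefore
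\[
\phi=f_*\circ\Psi_{1*}^{\beta_1}\circ\dots\circ\Psi_{s*}^{\beta_s}.
\]
This is the limit of the maps $(f\circ\Psi_1^{b_1}\circ\dots\circ\Psi_s^{b_s})_*$ as the integers $b_c$ tend to $\beta_c$.
\end{proof}

\begin{corollary}\label{bij}
Assertions (2) and (3) of Theorem \ref{A} hold.
\end{corollary}
\begin{proof}
We keep the notation of the preceding proof.

(2) It suffices to show that $s=0$. Otherwise, let $j$ be the least element of $I_1$, and let $C$ be the geometric generic fiber of $Y_j\to Y_{j-1}$. By the splitting, some cover of $C$ is a Frobenius twist of a curve defined over $\F$, and so descends to $\F$. Its Galois closure over $C$ then descends to $\F$ as well, together with all its automorphisms. Hence $C$ descends to $\F$, contrary to the hypothesis.

(3) By the hypothesis, the partition has only one nonempty part. So the $\alpha_j$ are all congruent modulo $\Z$. The inner automorphisms of $\Pi_Y$ are $G_k$-automorphisms, and they realize every degree vector $(|k|^\beta,\dots,|k|^\beta)$ with $\beta\in\widehat\Z$. After composing $\phi$ with a suitable one, we can apply Proposition \ref{integral}.
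\end{proof}

\subsection{The absolute version}

\begin{corollary}\label{abs}
Let $X$ and $Y$ be polycurves of positive dimension over finitely generated fields $k_1$ and $k_2$ of positive characteristic. Then $\Pi_X\cong\Pi_Y$ as profinite groups if and only if $X^{\pf}\cong Y^{\pf}$ as schemes.
\end{corollary}
\begin{proof}
Only one direction needs proof. Let $\phi:\Pi_X\to\Pi_Y$ be an isomorphism. If $k_1$ is infinite, then $G_{k_1}$ has no nontrivial finitely generated normal subgroup \cite[Proposition 16.11.6]{FJ}. In this case $\Pi_X$ is not finitely generated, and $\Delta_X$ is its largest finitely generated normal subgroup. If $k_1$ is finite, then $\Pi_X$ is finitely generated, and $\Delta_X$ is the kernel of the map to the maximal torsion-free abelian quotient \cite{KL}. The same holds for $Y$. So $k_1$ and $k_2$ are both finite or both infinite, and $\phi$ induces $G_{k_1}\cong G_{k_2}$.

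This isomorphism is induced by an isomorphism of algebraic closures that matches the perfect closures of $k_1$ and $k_2$. For infinite fields this is Pop's theorem \cite{Po}. For finite fields, choose $\ell$ different from both characteristics, and apply Theorem \ref{tower} to the filtration transported from $Y$. We get a curve $T_1$ over $k_1$ and an isomorphism $\Pi_{T_1}\cong\Pi_{Y_1}$ over $G_{k_1}\cong G_{k_2}$. Every isomorphism between the fundamental groups of two curves over finite fields is induced by an isomorphism of their universal covers \cite{Mo07}. This gives the required isomorphism of fields.

We may now identify the two perfect closures so that $\phi$ is an isomorphism over the Galois group. Theorem \ref{strong} completes the proof.
\end{proof}

\end{document}
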